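# Characterizing NTP₂ henselian valued fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Anscombe–Jahnke characterization of NIP henselian valued fields to the larger class of NTP₂ theories, in all characteristics and with no assumption on defect. In particular, a separably tame field, or a henselian field with small absolute Galois group, is NTP₂ if and only if its residue field is. Thus $\mathbb F_q((t^{\mathbb Q}))$ is NTP₂. In general the residue field must be supplemented by Galois-theoretic data, and we give an example showing this.

## 1. Introduction

### Previous results

For a valuation $v$ of mixed characteristic $(0,p)$, let $v_0$ be its finest coarsening of residue characteristic $0$, and $v_p$ its coarsest coarsening of residue characteristic $p$. Anscombe and Jahnke [AJ, Theorem 5.1] proved that a henselian $(K,v)$ is NIP if and only if $Kv$ is NIP and one of the following holds:

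- (a) $(K,v)$ has equal characteristic and is trivial or separably defectless Kaplansky;
- (b) $(K,v)$ has mixed characteristic, $v_p$ is finitely ramified, and $(Kv_p,\bar v)$ satisfies (a);
- (c) $(K,v)$ has mixed characteristic and $(Kv_0,\bar v)$ is defectless Kaplansky.

Boissonneau [B1, B2] proved that the same list works for $n$-dependence.

For NTP₂ only partial results were known. Transfer from the residue field holds in residue characteristic $0$ [C], and the method of Chernikov and Hils [CH] applies to Kaplansky and unramified fields (see also [B2, T]). Necessary conditions were found in [CKS, K3, B1]. Anscombe and Boissonneau [AB, §5] set the NTP₂ classification as a goal. They leave open even the case of $\mathbb F_q((t^{\mathbb Q}))$, for which they treat an additive fragment.

### New results

Let $(K,v)$ be henselian. Define a coarsening $u$ of $v$, definable in $(K,v)$, as follows:

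- if $\operatorname{char}Kv=0$, then $u=v$;
- if $\operatorname{char}K=p>0$, then $u$ is trivial;
- in mixed characteristic with $v_p$ finitely ramified, $u=v_p$;
- otherwise $u$ corresponds to the largest $p$-divisible convex subgroup of $vK$.

The **core** of $(K,v)$ is the valued field $K^\circ=(Ku,\bar v)$.

A field is **$p$-finite** if, for each $n$, its separable extensions of degree at most $n$ have a uniformly bounded finite number of cyclic extensions of degree $p$. This property depends only on the theory of the field.

We equip $RV(L)=L^\times/(1+\mathfrak m_L)$ with its group law, the field structure of $Lv$, and the order of $vL$. For a value-preserving automorphism $\sigma$ of $L$, let $I(\sigma,L)$ be the ideal of $\mathcal O_L$ generated by the elements $\sigma x/x-1$ for $x\in L^\times$.

The **Galois–residue structure** $\mathcal D(K)$ has two sorts for each $n$. They are the disjoint union of the groups $\operatorname{Gal}(L/K)$ and the disjoint union of the structures $RV(L)$, over all Galois $L\subseteq K^s$ of degree at most $n$. Its relations record:

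- inclusion between the fields $L$, the restriction maps of Galois groups, and the inclusions of $RV$-structures;
- the group laws, the $RV$-structures, and the action of $\operatorname{Gal}(L/K)$ on $RV(L)$;
- the relation $v(r)\in v(I(\sigma,L))$.

**Theorem A.** *A henselian valued field $(K,v)$ is NTP₂ if and only if both of the following hold.*

1. *The valuation $u$ is trivial, has residue characteristic $0$, or is finitely ramified.*
2. *Either $K^\circ$ is trivially valued and $Kv$ is NTP₂, or $K^\circ$ is nontrivially valued and $p$-finite (where $p=\operatorname{char}Kv$) and $\mathcal D(K^\circ)$ is NTP₂.*

In this language, the algebraic condition of [AJ] is (1) together with the requirement that a nontrivially valued core be $p$-finite with all bounds equal to zero.

In two main cases the residue field alone suffices. Recall that a henselian field of residue characteristic $p$ is *(separably) tame* if it is (separably) defectless with $p$-divisible value group and perfect residue field. Henselian fields of residue characteristic $0$ are tame.

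**Corollary B.** *Let $(K,v)$ be henselian. Suppose that $Kv$ is NTP₂ and that (a), (b) or (c) holds with "defectless Kaplansky" replaced by "tame". Then $(K,v)$ is NTP₂. The converse holds whenever the core is separably defectless.*

A field is *bounded* if it has finitely many separable extensions of each degree.

**Corollary C.** *A bounded henselian valued field is NTP₂ if and only if its residue field is. An algebraic extension of $\mathbb Q_p$, with its $p$-adic valuation, is NTP₂ if and only if it is finitely ramified or bounded.*

One cannot replace $\mathcal D(K^\circ)$ by $Kv$ in Theorem A:

**Proposition D.** *For odd $p$ there is a perfect, $p$-finite, henselian valued field of characteristic $p$ with residue field $\overline{\mathbb F}_p$ that has TP₂.*

The proof has two new ingredients. The first is an Ax–Kochen–Ershov embedding theorem relative to $\mathcal D$ that allows defect (§§3–4). Earlier principles for deeply ramified fields [JK, JKV] are relative to residue rings such as $\mathcal O/p$. The second is a count of Galois cocycles (§§5–6). It replaces the uniqueness of maximal immediate extensions used in [AJ].

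The Galois sorts are modelled on the treatment of PAC fields by Cherlin, van den Dries and Macintyre. The averaging in §3 adapts Tate's trace technique, and its tame step follows an idea of [KV].

## 2. Preliminaries

As usual, we take monster models to be saturated. NTP₂ is preserved under interpretations, naming constants and disjoint unions. We use the following known results.

**(F1) Ramification theory** [EP, Chapter 5]. Let $K$ be nontrivially valued and henselian, of residue characteristic $p$, with absolute Galois group $G$. Write $I_\sigma=I(\sigma,K^s)$. For a prime $\mathfrak p$ of $\mathcal O_{K^s}$, the group
$$P_{\mathfrak p}=\{\sigma\in G: I_\sigma\subseteq\mathfrak p\}$$
is the ramification group of the corresponding coarsening. It is a closed normal pro-$p$ subgroup, and is trivial if $p\notin\mathfrak p$. It maps onto the ramification group of every Galois subextension.

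If $p\in\mathfrak p$, then $\operatorname{cd}_p(G/P_{\mathfrak p})\le1$. Indeed, this quotient is an extension of an absolute Galois group in characteristic $p$ by a group of order prime to $p$. For $P=P_{\mathfrak m}$ we have $G/P=\operatorname{Aut}(RV(K^s)/RV(K))$.

**(F2) Uniformization** [K1, Theorem 1.1], [K2, Theorem 1.3]. Let $F$ be the henselization of a valued function field in one variable over an algebraically closed field $A$. For some $z\in F$, one of the following holds:

- (i) $v(z)\notin vA$ and $F=A(z)^h$;
- (ii) $z$ is a unit with residue transcendental over $Av$, and $F/A(z)^h$ is finite unramified;
- (iii) $F=A(z)^h$ is immediate over $A$.

Case (iii) is henselian rationality. In the other cases, choose $z$ whose value generates $vF/vA$, or whose residue is a separating element, and use that $A(z)$ is defectless.

**(F3)** Separably closed valued fields are NIP [AJ, Corollary 4.2].

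**(F4) Stable embeddedness** [CHr, Appendix]. Let $D$ be a union of sorts of a monster model, equipped with some $\emptyset$-definable relations. If all automorphisms of $D$ extend to the monster, then $D$ is stably embedded with exactly this induced structure. If $D$ is stably embedded, an elementary map on a small model $N$ that fixes $D(N)$ pointwise extends to an automorphism fixing $D$ pointwise.

**(F5) Array extension** [CH, Lemma 3.8]. Let $D$ be stably embedded with NTP₂ induced structure, and let $d$ be a small tuple from $D$. Suppose the rows of $(c_{ij})$ are mutually indiscernible and form a $b$-indiscernible sequence. Then there is an array $(c'_{ij}d_{ij})$ with these two properties such that $c'_{00}d_{00}\equiv_b c_{00}d$ and the rows of $(c'_{ij})$ have the same type as those of $(c_{ij})$. The lemma is stated for one definable set; its proof is unchanged for a union of sorts.

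**(F6)** NTP₂ fields of characteristic $p$ have finitely many Artin–Schreier extensions [CKS, Theorem 3.1], and so are $p$-finite by compactness. More precisely, in a field with infinitely many such extensions, the formula $\exists t\ x+z=y(t^p-t)$ has TP₂ [B1, Theorem 1.1].

**(F7)** Consider henselian fields that have residue characteristic $0$ or are finitely ramified. An inclusion of such fields is elementary if it is elementary on residue fields and value groups (see [AJ, §2]). The residue field and value group are stably embedded and orthogonal, and are pure after naming constants. For finite ramification see [ADJ, §6].

**Lemma 2.1.** *If a monster model is algebraic over a stably embedded union of sorts $D$ with NTP₂ induced structure, then it is NTP₂.*

*Proof.* Take a TP₂ array for $\varphi(x,y)$ with mutually indiscernible, $k$-inconsistent rows, and let $b$ realize its first column. Choose $d$ in $D$ and a formula $\chi(x,x')$ true of $(b,d)$ that has at most $n$ solutions for each $x'$. The same array witnesses TP₂ for $\exists x(\chi(x,x')\wedge\varphi(x,y))$, with $nk$-inconsistent rows. By stable embeddedness, $D$ has TP₂. ∎

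For henselian $K$, let $\widetilde K$ be the valued field $K^s$ viewed as a many-sorted structure whose $n$-th sort consists of the elements of degree at most $n$ over $K$. Its elementary extensions have the same form, and it interprets $\mathcal D(K)$. Automorphisms of $(K,v)$ extend to $\widetilde K$. By (F4) and Lemma 2.1,
$$(K,v)\text{ is NTP}_2\ \Longrightarrow\ \widetilde K\text{ and }\mathcal D(K)\text{ are NTP}_2.\tag{2.1}$$

We call a nontrivially valued henselian field $K$ of residue characteristic $p$ **semitame** if every finite separable extension $L$ satisfies the following:

- in characteristic $p$, the subfield $L^p$ is dense in $L$;
- in characteristic $0$, we have $L^\times=L^{\times p}(1+p\mathcal O_L)$.

This is an elementary condition, and it passes to separable algebraic extensions. The terminology is from [KR]. Parts (a) and (c) below are essentially in [K3, KR].

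**Lemma 2.2.**

*(a) In a nontrivially valued field of characteristic $p$ with finitely many Artin–Schreier extensions, the $p$-th powers are dense. Hence the value group is $p$-divisible and the residue field is perfect.*

*(b) A nontrivially valued, $p$-finite, henselian field of residue characteristic $p$ with $p$-divisible value group is semitame.*

*(c) If $K$ is semitame, $E/K$ is separable algebraic and $\sigma\in\operatorname{Aut}(E/K)$, then $I(\sigma,E)$ is idempotent. Hence it is prime or the unit ideal.*

*Proof.* (a) Fix finitely many representatives modulo the image of $y\mapsto y^p-y$. Given $a\neq0$, write $ac^{-p}=y^p-y+e$ with $e$ a representative. For $v(c)$ large, $v(y)=v(a)/p-v(c)$. So $a-(cy)^p=c^p(e-y)$ has arbitrarily large value.

(b) By (a) we may assume characteristic $0$. Let $L$ be a finite extension. By Kummer theory over $L(\zeta_p)$, the group $L^\times/L^{\times p}$ is finite. The same then holds for $Lv_p$, which is therefore perfect.

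Since $v_pL$ is $p$-divisible, each of the finitely many classes meets $1+\sqrt{p\mathcal O_L}$. Thus $L^\times=L^{\times p}(1+\pi\mathcal O_L)$ for some $\pi\in\sqrt{p\mathcal O_L}$. For $0\ne a\in\mathfrak m_L$, write $a=y^p(1+\pi e)$ with $e\in\mathcal O_L$. Then
$$(1+a)/(1+y)^p\in1+a\pi\mathcal O_L+p\mathcal O_L.$$
Finitely many iterations give the claim.

(c) Put $J=I(\sigma,E)$. In characteristic $p$, approximating $x$ by a $p$-th power shows that $J=J^p$. In characteristic $0$, writing $x=y^p(1+pa)$ gives $J\subseteq J^p+pJ$. So $J=J^p$ or $J=pJ$. In the second case $J\subseteq\bigcap_np^n\mathcal O_E$, and then $\sigma=1$ by (F1). ∎

## 3. Equivariant points

In this section $L$ is perfect and semitame, $\Omega=L^{alg}$, $\mathcal O=\mathcal O_\Omega$ and $G=\operatorname{Gal}(\Omega/L)$. The primes of $\mathcal O$ form a chain. By compactness, $I_\sigma$ attains a minimum on every nonempty closed subset of $P$.

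For a henselian valuation ring $V$, let $V\langle t\rangle$ be the henselization of $V[t]$ at $(\mathfrak m,t)$. It is a domain, algebraic over $V[t]$, and $V\langle t\rangle/\mathfrak pV\langle t\rangle=(V/\mathfrak p)\langle t\rangle$ for every prime $\mathfrak p$ of $V$.

Call $t'$ a *coordinate* if $t'\equiv\varepsilon t$ modulo $(\mathfrak m,t^2)$ for some $\varepsilon\in V^\times$. By the Jacobian criterion, $V\langle t'\rangle=V\langle t\rangle$. In particular $V\langle t\rangle/(t')=V$.

**Lemma 3.1.** *If $q\in R=V\langle t\rangle$ divides a nonzero element of $V$, then $q\in V\cdot R^\times$.*

*Proof.* The ring $R_{\mathfrak mR}$ is local and ind-étale over the Gauss valuation ring. So it is a valuation ring with the same value group as $V$. Hence $sq=cr$ with $c\in V$ and $r,s\in R\setminus\mathfrak mR$. As $s$ is a nonzerodivisor modulo $\mathfrak m$, the fibrewise flatness criterion shows that $R/sR$ is flat over $V$. Thus $r\in sR$, and $q=cg$ with $g\in R\setminus\mathfrak mR$.

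If $qq'=\lambda\in V\setminus\{0\}$, write $q'=c'g'$ in the same way. Then $gg'=\lambda/cc'$ is a constant outside $\mathfrak mR$, so $g$ is a unit. ∎

**Lemma 3.2.** *Let $G$ act on $R=\mathcal O\langle t\rangle$, extending its action on $\mathcal O$. Suppose that $t$ has open stabilizer and that $\sigma t-t\in I_\sigma R$ for all $\sigma\in P$. Then there is an equivariant $\mathcal O$-algebra map $R\to\mathcal O$.*

*Proof.* We first replace $t$ by a $P$-invariant coordinate. Suppose that $U\ne P$ is open and normal in $P$ and fixes $t$. Let $\mathfrak p$ be the minimum of $I_\sigma$ on $P\setminus U$. The image of $P_{\mathfrak p}$ in the $p$-group $P/U$ is normal and nontrivial. So some $\sigma\in P_{\mathfrak p}$ is central of order $p$ modulo $U$.

Put $E=\Omega^U$. The ideal $I(\sigma,E)\mathcal O$ is idempotent, so it is a prime $\mathfrak q\subseteq\mathfrak p$. By (F1), $\sigma U$ meets $P_{\mathfrak q}$. Minimality gives $\mathfrak q=\mathfrak p$.

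Choose $0\ne\pi\in\mathfrak p$ with $\sigma t-t\in\pi R$. By idempotence there is $x\in E^\times$ such that $\delta=v(\sigma x/x-1)$ satisfies $p\delta\le v(\pi)$. Put
$$c=\prod_{i=1}^{p-1}(1-\sigma^ix/x)^{-1},\qquad t'=\sum_{i=0}^{p-1}\sigma^i(ct).$$
Then $v(c)=-(p-1)\delta$, so $c\pi\in\mathfrak p$. Also $c=x^{p-1}/f'(x)$ for $f=\prod_i(X-\sigma^ix)$, so Euler's identity gives $\sum_i\sigma^ic=1$. Hence $t'-t\in c\pi R\subseteq\mathfrak pR$.

The coordinate $t'$ has open stabilizer and is fixed by the normal subgroup $U\langle\sigma\rangle$ of $P$. It still satisfies the hypothesis, because $I_\tau\supseteq\mathfrak p$ for $\tau\in P\setminus U$. After finitely many steps, $P$ fixes $t$.

Now an open normal subgroup $W\supseteq P$ of $G$ fixes $t$. Write $\sigma t\equiv\varepsilon_\sigma t$ modulo $(\mathfrak m,t^2)$. The characters $c\mapsto\operatorname{res}(\sigma c/c)$ of $(\Omega^W)^\times$, for $\sigma\in G/W$, are distinct because $\Omega^W/L$ is tame. By independence of characters, we can choose $c$ such that $\sum_\sigma(\sigma c/c)\varepsilon_\sigma$ is a unit. Then $t'=c^{-1}\sum_{\sigma\in G/W}\sigma(ct)$ is a coordinate, and $t'R$ is $G$-stable. Take the map $R\to R/t'R=\mathcal O$. ∎

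An action of $G$ on a valued field $B$ will always mean an action by valued field automorphisms with open stabilizers. Call an embedding $\psi:RV(B)\to RV(\Omega)$ **compatible** if it is equivariant and
$$\psi\big(v(I(\sigma,B))\big)\subseteq v(I_\sigma)\qquad\text{for all }\sigma\in P.$$

**Proposition 3.3.** *Let $G$ act on an algebraically closed valued field $B$. Let $A$ be a common algebraically closed, nontrivially valued, $G$-stable subfield of $B$ and $\Omega$, on which the two actions agree. Let $\psi$ be compatible and the identity on $RV(A)$. For every finite $G$-stable $S\subseteq B^\times$ there is an equivariant $A$-algebra map $\iota:A[S]\to\Omega$ with $\operatorname{rv}(\iota s)=\psi(\operatorname{rv}s)$ for all $s\in S$.*

*Proof.* It suffices to treat transcendence degree one. Indeed, the conclusion is a first-order statement about a finite extension of $L$. We may therefore replace $L$ by a $|B|^+$-saturated elementary extension, whose Galois group acts through $G$. For $G$-fixed $x\in B$, the one-variable case and saturation embed $A(x)^{alg}$ equivariantly into $\Omega$, inducing $\psi$. Since $B$ is algebraic over $B^G$, transfinite iteration embeds $B$.

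So let $F=A(S)^h\subseteq B$ have transcendence degree one over $A$. It is $G$-stable. Choose $z$ as in (F2).

**Cases (i) and (ii).** Choose $y\in\Omega$ with $\operatorname{rv}y=\psi(\operatorname{rv}z)$, and put $R=\mathcal O\langle t\rangle$. Define $j:A[z]\to R\otimes_{\mathcal O}\Omega$ by $j(z)=y(1+t)$. For $a\in A$ we have $v(y-a)\le v(y)$ and $\operatorname{rv}(y-a)=\psi(\operatorname{rv}(z-a))$. Factoring polynomials, we see that $j$ extends to $A(z)$ and satisfies
$$j(f)\in c(1+\mathfrak m_R)\quad\text{whenever }\operatorname{rv}c=\psi(\operatorname{rv}f).\tag{3.1}$$
The ring $\mathcal O_F$ is local and ind-étale over $\mathcal O_{A(z)}$, and $R$ is henselian. So $j$ extends uniquely to a local map $\mathcal O_F\to R$ inducing $\psi$ on residue fields. It then extends to $F$, and (3.1) still holds.

Let $\sigma\in G$ act semilinearly on $R$ by $1+t\mapsto j(\sigma z)/\sigma y$. This element lies in $1+\mathfrak m_R$ by (3.1). Then $\sigma j=j\sigma$ on $A(z)$, hence on $F$ by uniqueness of lifts. It follows that we have defined an action. For $\sigma\in P$, compatibility gives
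$$\frac{\sigma(1+t)}{1+t}=j\Big(\frac{\sigma z}{z}\Big)\frac{y}{\sigma y}\in1+I_\sigma R.$$
Compose $j$ with the map from Lemma 3.2.

**Case (iii).** A *chart* is an element $t=(z-a)/c\in\mathfrak m_F$ with $a,c\in A$. Put $R_t=\mathcal O_A\langle t\rangle\subseteq\mathcal O_F$. These rings form a chain, increasing with $v(c)$. "Eventually" refers to this order.

The set $\{v(z-a):a\in A\}$ has no maximum. So each $z-a$ eventually lies in $A^\times(1+t\mathcal O_A)$. Thus $\mathcal O_{A(z)}=\bigcup_t\mathcal O_A[t]_{(\mathfrak m,t)}$, and henselizing gives $\mathcal O_F=\bigcup_tR_t$.

*Claim 1. Eventually $R_t$ is $G$-stable.*

Fix $\sigma$. Choose charts with $R_{t_0}\subseteq\sigma R_{t_1}$. Let $t$ be any chart beyond $t_0$ with $\sigma R_{t_1}\subseteq R_t$, and write $t_0=e+\lambda t$. Let $h\in\mathfrak m_A$ be the value of $\sigma t_1$ at $t=0$, and write $\sigma t_1-h=tq$.

On $\sigma R_{t_1}$, the kernel of evaluation at $t=0$ is generated by $\sigma t_1-h$, and it contains $\lambda t=t_0-e$. So $q$ divides $\lambda$ in $R_t$. By Lemma 3.1, $(\sigma t_1-h)/c'$ is a coordinate of $R_t$ for some $c'\in A$. This coordinate is $\sigma t_2$ for a chart $t_2$.

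Thus $R_t=\sigma R_{t_2}$ is comparable with $\sigma R_t$. A positive power of $\sigma$ fixes $t$, so $R_t=\sigma R_t$. The chain $(\sigma R_t)_t$ depends only on $\sigma z$, which has finitely many possible values. Hence one threshold works for all $\sigma$.

*Claim 2. Eventually $\sigma t-t\in\mathfrak p_\sigma R_t$ for all $\sigma\in P$, where $\mathfrak p_\sigma=I_\sigma\cap A$.*

Write $\mathfrak p=\mathfrak p_\sigma$. Compatibility and $vF=vA$ give $I(\sigma,F)\subseteq\mathfrak p\mathcal O_F$. In particular $\sigma t-t\in\mathfrak p\mathcal O_F$. So it suffices to prove $\sigma t-t\in A+\mathfrak pR_t$. Since $\sigma c/c\in1+\mathfrak p$, this is equivalent to
$$\sigma z-z\in A+c\mathfrak pR_t.$$
This condition depends only on $\sigma z$ and $\mathfrak p$, and is monotone in $\mathfrak p$. For each of the finitely many values of $\sigma z$ there is a least $I_\sigma$. It therefore suffices to treat a single $\sigma\ne1$. Then $p\in\mathfrak p$.

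If $R_t/\mathfrak pR_t\to\mathcal O_F/\mathfrak p\mathcal O_F$ is injective for all $G$-stable $R_t$, we are done. Otherwise, for some $G$-stable $R_{t_0}$, the element $t_0$ is algebraic over $\mathcal O_A/\mathfrak p$ modulo $\mathfrak p\mathcal O_F$. As $A$ is algebraically closed, $t_0\in\mathcal O_A+\mathfrak p\mathcal O_F$. Hence eventually $t_0=e+\pi t$ with $e\in\mathfrak m_A$ and $\pi\in\mathfrak p$.

Expand $\sigma t_0=h_0+h_1(t_0-e)+h_2(t_0-e)^2$, with $h_0,h_1\in\mathcal O_A$ and $h_2\in R_{t_0}$. Substituting in $\sigma t=(\sigma t_0-\sigma e)/\sigma\pi$ gives
$$\sigma t\equiv\alpha+\beta t\pmod{\mathfrak pR_t},\qquad\alpha,\beta\in\mathcal O_A.$$
Now $\sigma$ acts trivially on $\mathcal O_A/\mathfrak p$, a domain of characteristic $p$, and some $\sigma^{p^n}$ fixes $t$. So $\beta^{p^n}\equiv1$, and hence $\beta\equiv1$ modulo $\mathfrak p$. This proves Claim 2.

Choose $t$ satisfying both claims and such that $S\subseteq A^\times(1+\mathfrak m_{R_t})$. The action on $R_t$ extends semilinearly to $\mathcal O\langle t\rangle$, and Lemma 3.2 gives the required map. ∎

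## 4. An Ax–Kochen–Ershov theorem relative to $\mathcal D$

Let $K$ be semitame, possibly imperfect. Let $\widetilde{\mathbb K}\succ\widetilde K$ be a monster model, with constants for $\widetilde K$. From now on $\Omega=\mathbb K^s$ and $G=\operatorname{Gal}(\Omega/\mathbb K)$. Compatibility is defined as before.

A subfield $B\subseteq\Omega$ is **closed** if it is small, separably closed and $G$-stable, it contains $K^s$, and $\Omega/B$ is separable. An embedding $\iota$ is *separable* if $\Omega/\iota(B)$ is separable. All field embeddings below preserve the valuation.

**Theorem 4.1.** *Let $A\subseteq B$ be closed. Let $\rho$ be any action of $G$ on $B$ that preserves $A$. Let $\iota_0:A\to\Omega$ be a separable $K^s$-embedding with $\iota_0\rho(\sigma)=\sigma\iota_0$ for all $\sigma$. Let $\psi:RV(B)\to RV(\Omega)$ be compatible for $\rho$ and extend the map induced by $\iota_0$. Then $\iota_0$ extends to a separable embedding $\iota:B\to\Omega$ that induces $\psi$ and satisfies $\iota\rho(\sigma)=\sigma\iota$.*

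*Proof.* Identify $A$ with its image. Equivariance places each $\iota(s)$ in a specified finite extension of $\mathbb K$. So the requirements form a small partial type, and it suffices to satisfy them on a finite $\rho$-stable set $S$. If $\mathbb K$ is perfect, this is Proposition 3.3.

Otherwise, enlarge $S$ so that it contains a $\rho$-fixed separating transcendence basis $\bar x$ of $A(S)/A$. This is possible because $B/A$ is separable and $B$ is separable algebraic over the fixed field of $\rho$. After inverting finitely many elements, we may assume that $A[S]$ is étale over $A[\bar x]$.

Pass to the perfect hulls of $A$, $B$ and $\mathbb K$. The $RV$-structures do not change, and compatibility persists by Lemma 2.2(c). Proposition 3.3 gives an equivariant map $\iota':A[S]\to\mathbb K^{alg}$ with the required $\operatorname{rv}$-values. The tuple $\iota'(\bar x)$ lies in $\mathbb K^{perf}$, in which $\mathbb K$ is dense.

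Choose $\bar y$ in $\mathbb K$ sufficiently close to $\iota'(\bar x)$. By the implicit function theorem there is a unique $\iota$ near $\iota'$ with $\iota(\bar x)=\bar y$. It has the same $\operatorname{rv}$-values on $S$. It is equivariant by uniqueness, and takes values in $\Omega$ by étaleness.

It remains to arrange separability. If the imperfection degree is finite, a $p$-basis of $K$ is a $p$-basis of both $B$ and $\Omega$, so every $K$-embedding of $B$ is separable. If it is infinite, choose $\bar y$ to be $p$-independent over $A\Omega^p$. Such tuples are dense: add $\varepsilon^p\bar e$ to a given $\bar y$, where $\varepsilon$ is small and $\bar e$ is $p$-independent over $A(\bar y)\Omega^p$. Then $\iota$ extends to a separable embedding of $A(S)$, so it preserves all instances of $p$-independence in $S$. ∎

**Corollary 4.2.**

*(a) $\mathcal D(\mathbb K)$ is stably embedded in $\widetilde{\mathbb K}$. Its induced structure is its own structure with constants for $\mathcal D(K)$.*

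*(b) Let $B$ be closed, with its natural action. Every separable equivariant $K^s$-embedding $B\to\Omega$ that induces the identity on $RV(B)$ extends to an automorphism of $\widetilde{\mathbb K}$.*

*Proof.* An automorphism $\Psi$ of $\mathcal D(\mathbb K)$ over $\mathcal D(K)$ gives automorphisms $\alpha$ of $G$ and $\psi$ of $RV(\Omega)$. They satisfy $\psi\sigma=\alpha(\sigma)\psi$ and $\psi(vI_\sigma)=vI_{\alpha(\sigma)}$.

Consider the $K^s$-isomorphisms $\iota$ between closed fields that induce $\psi$ and satisfy $\iota\sigma=\alpha(\sigma)\iota$. The identity of $K^s$ is one of them. Apply Theorem 4.1 with $\rho(\sigma)=\alpha^{-1}(\sigma)|_B$, and symmetrically for the inverse. This shows that these maps form a back-and-forth system. So each extends to an automorphism inducing $\Psi$. Now (a) follows from (F4), and (b) is the case $\Psi=\mathrm{id}$. ∎

## 5. Counting cocycles

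Assume in addition that $K$ is $p$-finite.

**Lemma 5.1.** *We have $\operatorname{cd}_p(G/P_{\mathfrak p})\le1$ for every prime $\mathfrak p$ of $\mathcal O_\Omega$.*

*Proof.* By (F1), it suffices to show that $P_{\mathfrak r}=1$ in mixed characteristic, where $\mathfrak r=\sqrt{p\mathcal O_\Omega}$. Suppose $\sigma\in P_{\mathfrak r}$ is nontrivial on a finite Galois extension $L/\mathbb K$. Then $I(\sigma,L)$ is a definable prime ideal that contains $p$ and is contained in $\mathfrak r$. So it equals $\bigcup_n\{x:p^nv(x)\ge v(p)\}$. This union is strictly increasing, contradicting saturation. ∎

A **filtered group** is a finite $p$-group $Q$ with a continuous $G$-action and $G$-stable normal subgroups $Q_{\mathfrak p}$. We require that $Q_{\mathfrak p}$ increase with $\mathfrak p$, that $Q_0=1$, and that $P_{\mathfrak p}$ act trivially on $Q/Q_{\mathfrak p}$. Quotients carry the image filtration.

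Let $Z(Q)$ be the set of continuous cocycles $\eta:G\to Q$ such that $\eta(P_{\mathfrak p})\subseteq Q_{\mathfrak p}$ for all $\mathfrak p$.

**Lemma 5.2.** *The size of $Z(Q)$ is bounded in terms of $|Q|$. For every $G$-stable normal subgroup $V$, the map $Z(Q)\to Z(Q/V)$ is surjective and all its fibres have the same size.*

*Proof.* The kernel $U$ of the action has index at most $|Q|!$. By $p$-finiteness, its maximal pro-$p$ quotient has boundedly many generators. A cocycle is determined by its restriction to $U$, which is a homomorphism, and by its values on coset representatives. This bounds the number of all cocycles.

For the second assertion we may assume by induction that $V$ is minimal nontrivial. Then $V$ is central, and each $V\cap Q_{\mathfrak p}$ is $1$ or $V$. Every nonempty fibre is a torsor under $Z(V)$, where $V_{\mathfrak p}=V\cap Q_{\mathfrak p}$. It remains to lift a given $\eta'\in Z(Q/V)$.

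Fix $\mathfrak p$ with $V\cap Q_{\mathfrak p}=1$. The image of $\eta'$ in $Q/VQ_{\mathfrak p}$ is a cocycle of $G/P_{\mathfrak p}$. It lifts to a cocycle $G/P_{\mathfrak p}\to Q/Q_{\mathfrak p}$, because $H^2(G/P_{\mathfrak p},V)=0$. Since
$$Q=(Q/V)\times_{Q/VQ_{\mathfrak p}}(Q/Q_{\mathfrak p}),$$
we obtain a lift $\eta$ of $\eta'$ with $\eta(P_{\mathfrak p})\subseteq Q_{\mathfrak p}$. For $\mathfrak q\subseteq\mathfrak p$ it also satisfies $\eta(P_{\mathfrak q})\subseteq Q_{\mathfrak p}\cap VQ_{\mathfrak q}=Q_{\mathfrak q}$.

There are only finitely many lifts, so one of them works for all $\mathfrak p$ with $V\cap Q_{\mathfrak p}=1$. At the remaining primes $V\subseteq Q_{\mathfrak p}$, and the condition is automatic. ∎

## 6. Transfer

We first package the method of [CH]. Work in any monster model with a stably embedded union of sorts $D$ whose induced structure is NTP₂. Suppose $\varphi(x,y)$ has TP₂ with $k$-inconsistent rows. By Ramsey's theorem and compactness, there are $b,a$ such that $\varphi(b,a)$ holds and $a$ is good in the following sense.

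A small tuple $c$ extending $a$ is **good** if there is an array $(c_{ij})_{i<\omega,\,j\in\mathbb Z}$ with mutually indiscernible rows such that, for each $i$, we have $c_{i0}\equiv_bc$ and $\{\varphi(x,a_{ij}):j\in\mathbb Z\}$ is $k$-inconsistent. Here $a_{ij}$ is the subtuple of $c_{ij}$ corresponding to $a$.

**Lemma 6.1.**

*(a) Goodness is preserved by small increasing unions and by adjoining small tuples from $D$.*

*(b) If $c$ is good, there are a good model $M'\supseteq c$ and an automorphism $\tau$ of the monster such that:*

- *$\tau M'=M'$;*
- *$\{\varphi(x,\tau^ja):j\in\mathbb Z\}$ is $k$-inconsistent;*
- *$\theta(b,e)\leftrightarrow\theta(b,\tau e)$ for every NIP formula $\theta$ and every tuple $e$ from $M'$.*

*Proof.* (a) Use compactness for unions. For tuples from $D$, extract a $b$-indiscernible sequence of rows and apply (F5).

(b) Take a witnessing array with very many rows. By Ramsey's theorem and compactness, it lies in a model with Skolem functions in which the rows remain mutually indiscernible. Let $M_i$ be the Skolem hull of row $i$, enumerated by terms. Keep infinitely many rows for which $\operatorname{tp}(M_i/b)$ is the same. Conjugating over $b$, assume $c_{00}=c$.

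The hull of $(c_{0j})_{|j|\le n}$ is good, as witnessed by the hulls of consecutive blocks of length $2n+1$. So $M'=M_0$ is good by (a). Shifting row $i$ induces an automorphism $\tau_i$ of $M_i$. Let $\tau$ extend $\tau_0$.

Suppose $\theta(b,e)$ and $\theta(b,\tau e)$ differ. Then the same happens for the corresponding tuple $e_i$ in every $M_i$. For every set of rows, there is an automorphism $g$ that shifts those rows and fixes the others. The elements $g^{-1}b$ shatter $(e_i)$, so $\theta$ has IP. ∎

**Theorem 6.2.** *If $K$ is semitame and $p$-finite, and $\mathcal D(K)$ is NTP₂, then $(K,v)$ is NTP₂.*

*Proof.* Suppose not. Work in $\widetilde{\mathbb K}$, with $a,b$ as above in $\mathbb K$. By Corollary 4.2(a), Lemma 6.1 applies with $D=\mathcal D(\mathbb K)$.

For a small model $M$, let $\Lambda_M$ be the field generated by $M$ and $b$ under the $\lambda$-functions of $\mathbb K$. It is the smallest field containing $M(b)$ over which $\mathbb K$ is separable; in characteristic $0$ it is $M(b)$. Put
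$$F_M=\Lambda_M^h,\qquad B_M=F_M^s,\qquad H_M=\operatorname{Gal}(B_M/F_MM^s).$$
The field $B_M$ is closed. Let $Q_M$ be the subgroup of $H_M$ acting trivially on $RV(B_M)$. It is pro-$p$ and normal in $\operatorname{Gal}(B_M/F_M)$.

Call $M$ *immediate* if $F_M/M$ is immediate. In that case $RV(B_M)=RV(M^s)$ and $H_M=Q_M$. Every good tuple lies in a good immediate model: take the union of good models $M_n$ with $RV(F_{M_n})\subseteq RV(M_{n+1})$.

**Step 1: a finite set controls $\varphi$.** Fix a good immediate model $M_0$. Consider the separable $M_0^s$-embeddings $\iota:B_{M_0}\to\Omega$ with $\iota(F_{M_0})\subseteq\mathbb K$. They form a type-definable set.

For each $s\in B_{M_0}$, the condition "$\iota\sigma s=\sigma\iota s$ for all $\sigma\in G$" is first-order. If it holds for all $s$, then Corollary 4.2(b) gives $\varphi(\iota b,a)$. By compactness there is a finite set $S\subseteq B_{M_0}$, stable under $\operatorname{Gal}(B_{M_0}/F_{M_0})$, such that for these embeddings
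$$\iota\sigma|_S=\sigma\iota|_S\ \text{ for all }\sigma\in G\quad\Longrightarrow\quad\varphi(\iota b,a).\tag{6.1}$$

**Step 2: minimizing ramification.** Choose a good model $M\supseteq M_0$ for which the image of $Q_M$ in $\operatorname{Sym}(S)$ is as small as possible. The images of $Q_M$ and $H_M$ decrease as $M$ grows, so we may take $M$ immediate.

Apply Lemma 6.1(b) to $M$, obtaining $M'$ and $\tau$. Write $\Lambda,F,B,H,Q$ for the objects attached to $M'$. By minimality and the equality $H_M=Q_M$,
$$H\text{ and }Q\text{ have the same image in }\operatorname{Sym}(S).\tag{6.2}$$

**Step 3: shifting while fixing $b$.** Let $f$ be a term in the field operations and $\lambda$-functions. These functions are restrictions of those of $\Omega$. By (F3), the formulas $f(x,y)=0$ and $v(f(x,y))\ge\gamma$ are NIP. So is $v(f(x,y))\in\Sigma_{y'}$ for any definable family of final segments $\Sigma_{y'}$, since on a finite set each final segment is given by a threshold $\gamma$.

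By Lemma 6.1(b), $\tau|_{M'}$ therefore extends to a valued field automorphism $\hat\tau$ of $\Lambda$ fixing $b$. Extend it to $F$. As $F/M'$ is regular, we can extend it further to $B$ so that it agrees with $\tau$ on $M'^s$.

Let $\mathfrak q$ be a prime of $\mathcal O_\Omega$ such that $\mathfrak q\cap\mathbb K$ is $M'$-definable. The statement about final segments gives
$$\hat\tau(\mathfrak q\cap B)=\tau(\mathfrak q)\cap B.\tag{6.3}$$
Here we use that primes of $\mathcal O_B$ are determined by their traces on $\Lambda$.

Let $r:G\to\operatorname{Gal}(B/F)$ be restriction. Define
$$S_j=\hat\tau^jS,\qquad r_j(\sigma)=\hat\tau^j\,r(\tau^{-j}\sigma\tau^j)\,\hat\tau^{-j},\qquad\eta_j(\sigma)=r_j(\sigma)r(\sigma)^{-1}.$$
The homomorphisms $r_j$ and $r$ agree on $M'^s$. So $\eta_j$ is a cocycle with values in $H$, where $G$ acts by conjugation through $r$.

The map $\hat\tau$ normalizes $H$ and $Q$. By (6.2), they have the same image $Q^{(j)}$ in $\operatorname{Sym}(S_j)$. Thus $\eta_j$ induces a cocycle $\bar\eta_j:G\to Q^{(j)}$.

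Put $Q_{\mathfrak p}=\{g\in Q:I(g,B)\subseteq\mathfrak p\}$. Ramification groups are normal, so $[r(P_{\mathfrak p}),Q]\subseteq Q_{\mathfrak p}$. Hence every finite continuous $G$-quotient of $Q$ is a filtered group.

**Step 4: $\bar\eta_j\in Z(Q^{(j)})$.** For some finite Galois $L_0/M'$, the group $\operatorname{Gal}(B/FL_0)$ acts on $S_j$ through the $p$-group $Q^{(j)}$. So both $r$ and $r_j$ become trivial on $S_j$ over a finite Galois $p$-extension of $L_0\mathbb K$.

For every finite separable $L/M'$, the fields $L\prec L\mathbb K$ have the same finite number of cyclic extensions of degree $p$. By induction, our $p$-extension therefore comes from a finite extension of $M'$. Hence there is a finite Galois $L/M'$ such that $r(\sigma)|_{S_j}$ and $r_j(\sigma)|_{S_j}$ depend only on $\sigma|_L$.

Let $\sigma\in P_{\mathfrak p}$. The ideal $\mathfrak q=I(\sigma,L\mathbb K)\mathcal O_\Omega$ is a prime contained in $\mathfrak p$, and $\mathfrak q\cap\mathbb K$ is $M'$-definable. By (F1), choose $\sigma_0\in P_{\mathfrak q}$ agreeing with $\sigma$ on $L$. Then $I(r(\sigma_0),B)\subseteq\mathfrak q$.

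Since $\tau^{-j}\sigma_0\tau^j\in P_{\tau^{-j}\mathfrak q}$, equation (6.3) also gives $I(r_j(\sigma_0),B)\subseteq\mathfrak q$. So $\eta_j(\sigma_0)\in Q_{\mathfrak q}\subseteq Q_{\mathfrak p}$. As $\bar\eta_j(\sigma)=\bar\eta_j(\sigma_0)$, Step 4 follows.

**Step 5: counting.** By Lemma 5.2 there is $C$ with $|Z(Q^{(j)})|\le C$ for all $j$. Let $\bar Q$ be the image of $Q$ in $\operatorname{Sym}(S_1\cup\dots\cup S_{kC})$. For each $1\le j\le kC$, the same lemma shows that a proportion at least $1/C$ of $Z(\bar Q)$ maps to $\bar\eta_j$. So some element of $Z(\bar Q)$ maps to $\bar\eta_j$ for all $j$ in a set $J$ of size $k$.

By Lemma 5.2 and an inverse limit of nonempty finite sets, this element lifts to a continuous cocycle $\eta:G\to Q$ with $\eta(P_{\mathfrak p})\subseteq Q_{\mathfrak p}$ for all $\mathfrak p$.

Put $\rho(\sigma)=\eta(\sigma)r(\sigma)$. This action fixes $F$ and agrees with the natural action on $M'^s$ and on $RV(B)$. Taking $\mathfrak p=I_\sigma$ shows that the inclusion $RV(B)\subseteq RV(\Omega)$ is compatible for $\rho$. Theorem 4.1 gives a separable $M'^s$-embedding $\iota:B\to\Omega$ with $\iota\rho(\sigma)=\sigma\iota$. In particular $\iota(F)\subseteq\mathbb K$.

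For $j\in J$, let $\iota_j$ be the restriction of $\tau^{-j}\iota\hat\tau^j$ to $B_{M_0}$. It is an embedding of the kind considered in Step 1. The actions $\rho$ and $r_j$ agree on $S_j$. So for $s\in S$ and $\sigma\in G$,
$$\iota_j(\sigma s)=\tau^{-j}\,\iota\,r_j(\tau^j\sigma\tau^{-j})\,\hat\tau^js=\sigma\,\iota_j(s).$$
By (6.1), $\varphi(\tau^{-j}\iota b,a)$ holds. Thus $\varphi(\iota b,\tau^ja)$ holds for all $j\in J$, contradicting $k$-inconsistency. ∎

The next lemma is a direct application of the method of [CH].

**Lemma 6.3.** *Let $(K,u)$ be henselian, and either of residue characteristic $0$ or finitely ramified. If $v$ refines $u$ and $(Ku,\bar v)$ is NTP₂, then $(K,v)$ is NTP₂.*

*Proof.* Work in a monster model of $(K,u,v)$ with constants for $K$. This structure arises from $(K,u)$ by enriching the stably embedded residue field. By (F7), the union $D$ of the residue field and value group of $u$ is stably embedded with NTP₂ induced structure.

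Suppose there is TP₂. By Lemma 6.1 there is a good model $M$ such that $M(b)/M$ is immediate for $u$. Choose $\tau$ by applying Lemma 6.1(b) to $M$. Quantifier-free formulas for $u$ are NIP, so $b$ and $\tau^{-j}b$ have the same quantifier-free $u$-type over $M$.

The $u$-henselizations of $M(b)$ and $M(\tau^{-j}b)$ are therefore isomorphic over $M$. They are elementary submodels for $u$, by (F7). By (F4), the isomorphism extends to an automorphism fixing the whole residue field. This automorphism preserves $v$. Hence $\varphi(b,\tau^ja)$ holds for all $j$, a contradiction. ∎

## 7. Proofs of the main results

### Theorem A

Assume (1) and (2). If the core is nontrivially valued, its value group is $p$-divisible. This holds by definition in mixed characteristic and by Lemma 2.2(a) in characteristic $p$. The core is then semitame by Lemma 2.2(b), and NTP₂ by Theorem 6.2. So the core is NTP₂ in either case of (2). If $u$ is trivial we are done; otherwise apply Lemma 6.3.

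Conversely, let $(K,v)$ be NTP₂. We may assume that it is $\aleph_1$-saturated. The core and the residue field are interpretable, hence NTP₂. So is $\mathcal D(K^\circ)$, by (2.1). A core of characteristic $p$ is $p$-finite by (F6).

It remains to prove (1) and $p$-finiteness in mixed characteristic when $v_p$ is not finitely ramified. We follow the strategy of [B1].

*Claim. If $(L,v)$ is henselian and NTP₂, and $w$ is a coarsening with $\operatorname{char}Lw=p$, then $Lw$ has finitely many Artin–Schreier extensions.*

Otherwise (F6) gives arbitrarily large finite TP₂ patterns in $Lw$ for $\exists t\ x+z=y(t^p-t)$, with all parameters $y$ nonzero. Given such a pattern, lift its parameters and its finitely many path solutions to $\mathcal O_w$. Choose a $w$-unit $c$ such that $v(cx)\ge0$ for these solutions $x$.

The condition $v(cx)\ge0$ implies $x\in\mathcal O_w$. For such $x$, Hensel's lemma shows that the equation is solvable in $L$ exactly when its reduction is solvable in $Lw$. So the conjunction of the two formulas has TP₂ in $(L,v)$. This proves the claim.

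Take an $\aleph_1$-saturated elementary extension $(K',v',w)$ of $(K,v,v_p)$. Since $v_p$ is not finitely ramified, $w$ has a proper coarsening of residue characteristic $p$. By the claim and Lemma 2.2(a), $K'w$ is perfect. Hence $Kv_p$ is perfect.

By saturation, $(Kv_0,\bar v_p)$ is maximal with value group $\mathbb R$ (see [AK, §4] and the proof of [AJ, Theorem 3.5]). Together with the perfectness of $Kv_p$, this shows that the convex subgroup generated by $v(p)$ is $p$-divisible. So $u$ has residue characteristic $0$, which gives (1).

The valuation induced by $v_p$ on $K^\circ$ is defectless, being a composition of defectless valuations [AJ, §2]. It has $p$-divisible value group and perfect residue field. So every cyclic extension of degree $p$ of a finite extension of $K^\circ$ is unramified for this valuation. By the claim there are finitely many of them. Saturation makes the bounds uniform. ∎

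### Corollaries B and C

We may assume that $K$ is saturated. Suppose $Kv$ is NTP₂, and let $E$ be the core. By saturation, the sequence
$$1\to(Kv)^\times\to RV(E)\to vE\to0$$
splits. An ordered abelian group with predicates for final segments is NIP, by the Gurevich–Schmitt theorem and Shelah's theorem on externally definable sets. Therefore
$$RV(E),\text{ with any predicates for final segments of }vE,\text{ is NTP}_2.\tag{7.1}$$

*Proof of Corollary B.* The modified list says exactly that (1) holds and that $E$ is trivially valued or separably tame. By Theorem A we need only consider nontrivially valued $E$.

Cyclic extensions of degree $p$ of finite separable extensions of $E$ are unramified. So $E$ is $p$-finite, by (F6) applied to $Kv$.

Since $P=1$, we have $G_E=\operatorname{Aut}(RV(E^s)/RV(E))$. Moreover, $RV(L)$ is the fixed part of $G_L$, and $I(\sigma,L)=\mathcal O_L$ for $\sigma\ne1$. Thus $\mathcal D(E)$ is canonically determined by the inclusion $RV(E)\subseteq RV(E^s)$.

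Every automorphism of $RV(E)$ extends to $RV(E^s)$: first extend it to the algebraically closed residue field, then use that $RV(E^s)$ is divisible. By (F4), $RV(E)$ is stably embedded and pure in $\mathcal D(E)$.

Each $RV(L)$ is generated over $RV(E)$, as an $RV$-structure, by finitely many algebraic elements, and these determine $L$. So $\mathcal D(E)$ is algebraic over $RV(E)$. It is NTP₂ by (7.1) and Lemma 2.1, and Theorem A applies.

Conversely, if $(K,v)$ is NTP₂, a nontrivially valued core is semitame by Theorem A and Lemma 2.2. It has $p$-divisible value group and perfect residue field. So it is separably tame if it is separably defectless. ∎

*Proof of Corollary C.* Let $K$ be bounded with $Kv$ NTP₂. Boundedness passes to elementary extensions and to the core $E$, and it implies $p$-finiteness.

Condition (1) needs checking only in mixed characteristic with $v_p$ not finitely ramified. There $K^\times/K^{\times p}$ is finite, so $Kv_p$ is perfect, and (1) follows by saturation as in the proof of Theorem A.

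Any finitely many sorts of $\mathcal D(E)$ involve only finitely many fields $L$. Each $RV(L)$ is a finite union of cosets of $RV(E)\cdot(Lv)^\times$, and $Lv/Ev$ is finite. So $RV(L)$ with its Galois action is interpretable in $RV(E)$ with parameters. The ideals $I(\sigma,L)$ add finitely many final segments. By (7.1), $\mathcal D(E)$ is NTP₂, and Theorem A applies. The converse is clear.

Now let $K/\mathbb Q_p$ be algebraic. Its residue field is finite or bounded PAC, hence simple and so NTP₂. Thus $K$ is NTP₂ if it is bounded or finitely ramified.

If $K$ is NTP₂ and not finitely ramified, Theorem A shows that it is its own core and is $p$-finite. The group $G_K/P$ is topologically generated by two elements. So for open normal subgroups $N$ of a given index there are finitely many possibilities for $NP$. As $NP/N$ is a $p$-group, $p$-finiteness leaves finitely many possibilities for $N$. Hence $K$ is bounded. ∎

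### Proposition D

Let $\Gamma\subseteq\mathbb R$ be a free $\mathbb Z[1/p]$-module of countably infinite rank. Let $K_0=\overline{\mathbb F}_p(t^\Gamma)^h$, a perfect field. Let $G_0$ be its absolute Galois group and $P$ its ramification group. The quotient $T=G_0/P$ has order prime to $p$, and its quadratic characters correspond to $\Gamma/2\Gamma$.

Let $\chi\ne1$ correspond to the class of $\gamma>0$. The equation $x^p-x=t^{-\gamma/2}$ has no root in the maximal tame extension $\overline{\mathbb F}_p(t^{\mathbb Q\Gamma})^h$. Indeed, a root would lie in $\overline{\mathbb F}_p(t^\Delta)^h$ for a finitely generated group $\Delta\ni\gamma/2$. Write $\gamma/2=p^n\delta$ with $\delta\in\Delta\setminus p\Delta$. Then $x^p-x=t^{-\delta}$ would also have a root in that field, which is impossible by comparing values.

So $P$ has the $G_0$-module $\mathbb F_p(\chi)$ as a quotient. These simple modules are pairwise nonisomorphic. For any $X\subseteq(\Gamma/2\Gamma)\setminus\{0\}$ we therefore get a surjection
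$$P\to V=\prod_{\chi\in X}\mathbb F_p(\chi).$$
Let $N$ be its kernel. Choose a minimal closed subgroup $H$ with $HN=G_0$, and let $K$ be its fixed field. Then $K/K_0$ is purely wild, so $K$ has value group $\Gamma$ and residue field $\overline{\mathbb F}_p$.

By Schur–Zassenhaus, $H=(H\cap P)\rtimes T$. By Maschke's theorem and the minimality of $H$, the Frattini quotient of $H\cap P$ is $V$. For every finite simple $\mathbb F_p[H]$-module $W$ it follows that
$$H^1(H,W)=\operatorname{Hom}_T(V,W).$$
This space has dimension $1$ if $W\cong\mathbb F_p(\chi)$ with $\chi\in X$, and is zero otherwise.

By Shapiro's lemma, $\dim H^1(U,\mathbb F_p)\le[H:U]$ for every open $U\le H$. So $K$ is $p$-finite. Shapiro's lemma also shows that the quadratic extension attached to $\chi$ has an Artin–Schreier extension exactly when $\chi\in X$. Hence $X$ is definable in $(K,v)$.

Index a basis of $\Gamma/2\Gamma$ by symbols $a_{ij}$, for $i,j<\omega$, and $b_f$, for $f\in\omega^{<\omega}$. Take
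$$X=\{a_{i,f(i)}+b_f:\ f\in\omega^{<\omega},\ i<|f|\}.$$
The formulas $x+a_{ij}\in X$ are pairwise inconsistent in each row, and $b_f$ realizes the finite path $f$. So $(K,v)$ has TP₂. ∎
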